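\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vq}{\mathbf{q}}
\newcommand{\vB}{\mathbf{B}}
\newcommand{\vQ}{\mathbf{Q}}
\newcommand{\tS}{\mathbb{S}}
\newcommand{\tI}{\mathbb{I}}
\newcommand{\tT}{\mathbb{T}}
\newcommand{\tD}{\mathbb{D}}
\newcommand{\tM}{\mathbb{M}}
\newcommand{\tP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
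\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\intO}[1]{\int_\Omega #1\dx}
\newcommand{\ep}{\varepsilon}

\title{Dissipative weak solutions to the 2D Savage--Hutter model\\ for arbitrary finite energy data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the two-dimensional Savage--Hutter system with Coulomb friction, and in particular the shallow water system, has a global weak solution satisfying the energy inequality for every initial datum of finite energy, vacuum included. Each datum determines a time $T^*\in[0,\infty]$. Before $T^*$ the solution is unique and satisfies the energy equality, also in local form on every time interval where it is bounded. At $T^*$, if finite, it branches into infinitely many solutions which afterwards satisfy the local energy inequality. An example shows that the local inequality cannot be achieved for all data at all positive times. It can be achieved if the initial energy is raised by an arbitrarily small amount.
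\end{abstract}

\section{Introduction}

In the description of avalanches due to Savage and Hutter \cite{SH}, a thin layer of granular material slides over a rough bed under dry friction. Its height $h\ge0$ and its mean velocity $\vu$ obey
\begin{align}
\partial_th+\Div(h\vu)&=0,\label{mass}\\
\partial_t(h\vu)+\Div(h\vu\otimes\vu)+\nabla(ah^2)&=h(\vf-\gamma\vB),\label{mom}
\end{align}
together with Coulomb's law
\begin{equation}\label{coul}
|\vB|\le1,\qquad \vB\cdot\vu=|\vu|.
\end{equation}
Thus $\vB=\vu/|\vu|$ where the material moves, while at rest $\vB$ may be any vector of the closed unit disc. We work on the torus $\Omega=\R^2/\mathbb Z^2$ and assume that
\begin{equation}\label{coef}
a>0\ \text{is constant},\qquad \gamma\in C(\Omega),\ \gamma\ge0,\qquad \vf\in C([0,\infty)\times\Omega;\R^2).
\end{equation}
For $\gamma=0$ and $\vf=0$ this is the shallow water system, that is, the isentropic Euler system with adiabatic exponent $2$.

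We write $\vm=h\vu$ and $U=(h,\vm)$, and we set $\vu=0$ where $h=0$. The energy density, the energy flux and the total energy are
\[
E(U)=\tfrac12h|\vu|^2+ah^2,\qquad \vQ(U)=(E(U)+ah^2)\vu,\qquad \cE(U)=\intO{E(U)}.
\]
The functional $\cE$ is strictly convex and weakly lower semicontinuous. The initial datum $U_0=(h_0,h_0\vu_0)$ is only required to satisfy
\begin{equation}\label{data}
h_0\ge0,\qquad M:=\intO{h_0}>0,\qquad E_0:=\cE(U_0)<\infty .
\end{equation}

A \emph{weak solution} on $[0,T)$, $T\le\infty$, is a function $U\in C_{\rm weak}([0,T);L^2\times L^{4/3})$ with $U(0)=U_0$, $h\ge0$ and locally bounded total energy, which solves \eqref{mass}, \eqref{mom} in the sense of distributions for some measurable $\vB$ satisfying \eqref{coul}. As in \cite{FGS}, it is called \emph{dissipative} if
\begin{equation}\label{gei}
\cE(U(\tau))+\int_0^\tau\!\!\intO{(\gamma|\vm|-\vf\cdot\vm)}\dt\le E_0\qquad\text{for all }\tau\in[0,T).
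\end{equation}
It satisfies the \emph{local energy inequality} on an open time interval $J$ if $\vQ(U)\in L^1_{\rm loc}(J\times\Omega)$ and
\begin{equation}\label{lei}
\partial_tE(U)+\Div\vQ(U)+\gamma|\vm|-\vf\cdot\vm\le0\qquad\text{in }\mathcal D'(J\times\Omega).
\end{equation}
This is the usual entropy condition for the system.

Gwiazda constructed entropy solutions in one space dimension \cite{Gw1} and measure-valued solutions in two \cite{Gw2}; see also \cite{GSW}. Feireisl, Gwiazda and \'Swierczewska-Gwiazda \cite{FGS} obtained infinitely many weak solutions for data of class $C^2$ with $h_0>0$, by the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}. In general these solutions violate \eqref{gei} through a jump of the energy at $t=0$. The same paper proves weak--strong uniqueness for dissipative solutions, but asserts their existence only for specially constructed $\vu_0$.

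For the isentropic Euler system, Chen, Vasseur and Yu \cite{CVY} found a dense set of data with infinitely many solutions satisfying the energy inequality. Boutros and Markfelder \cite{BM} did the same with the local energy inequality. Existence of an admissible weak solution for \emph{every} datum is listed as open in \cite{FJL}. For the incompressible Euler system, this question has recently been settled by Demmel and Wiedemann \cite{DW}, who leave the local energy inequality open. Armegioiu \cite{Ar} then showed that the incompressible solution is unique exactly when all admissible solutions conserve energy.

We prove the following for all data \eqref{data}.
\begin{itemize}
\item For each $\ep>0$ there are infinitely many global weak solutions satisfying \eqref{lei} on $(0,\infty)$, and \eqref{gei} with $E_0+\ep$ in place of $E_0$ (Theorem \ref{T1}).
\item Our main result, Theorem \ref{T2}, is that a global dissipative solution exists. It is unique up to a time $T^*\in[0,\infty]$. Before $T^*$ it satisfies \eqref{lei} with equality on any time interval where it is bounded. If $T^*<\infty$, it has infinitely many dissipative continuations satisfying \eqref{lei} on $(T^*,\infty)$.
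\end{itemize}
One would like to have \eqref{gei} and \eqref{lei} together at all times. Theorem \ref{T3} shows that this is impossible for some finite energy data. To our knowledge, these results are new even for $\gamma=0$, $\vf=0$.

Several ideas come from earlier work. Restarting a subsolution to release its energy defect is used in \cite{FJL,DW}. In \cite{DW} the released energy pays for a regularization that preserves the datum. Countable convex combinations of restarted subsolutions, and a subdivision of time at the doublings of an energy defect, appear in \cite{Ar}. Vacuum is removed by convex combinations in \cite{CVY}, and the energy flux is treated as an unknown of the differential inclusion in \cite{GK,Ma,BM}. We add a convex relaxation that includes the multivalued friction, a regularization of compressible subsolutions that leaves the datum unchanged, and an argument deriving the local energy balance from uniqueness.

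\section{Infinitely many weak solutions}

We call a weak solution \emph{strictly admissible after time $s$} if the following holds in $(s,\infty)\times\Omega$: the height is smooth and positive, the velocity is locally bounded and a.e.\ nonzero, and the left-hand side of \eqref{lei} is at most $-\mu(t)$ for some continuous $\mu>0$.

\begin{Theorem}\label{T1}
Assume \eqref{coef} and \eqref{data}, and let $\ep>0$. There are infinitely many weak solutions on $[0,\infty)$ which are strictly admissible after time $0$ and satisfy \eqref{gei} with $E_0+\ep$ in place of $E_0$.
\end{Theorem}

The theorem follows from Proposition \ref{P} below, which we also use in Section \ref{S3}. Throughout, $\|\cdot\|_p$ is the norm of $L^p(\Omega)$.

\subsection{Relaxation of the nonlinear terms}

We use the variables $Z=(h,\vm,\tS,\vb,d)\in\R\times\R^2\times\R^{2\times2}_{\rm sym}\times\R^2\times\R$. A weak solution corresponds to states
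\begin{equation}\label{pure}
Z=(h,\ h\vu,\ h\vu\otimes\vu+ah^2\tI,\ h\vB,\ h|\vu|),\qquad h\ge0,\quad \vB\text{ as in \eqref{coul}}.
\end{equation}
For such states $E=\frac12\tr\tS$, so the energy inequality is linear in $Z$. Let $\cC$ be the closed convex cone generated by
\[
g(v)=(1,\ v,\ v\otimes v,\ v/|v|,\ |v|),\qquad v\in\R^2\setminus\{0\}.
\]
Let $z_*=M(1,0,\frac14\tI,0,\frac23)$, which is $M$ times the average of $g$ over the unit disc. With $\mathbf e=(0,0,\tI,0,0)$, put
\[
\cK=\{Z:\ Z-ah^2\mathbf e\in\cC\},\qquad Z_*=z_*+aM^2\mathbf e,\qquad
\cK_\theta=(1-\theta)\cK+\theta Z_*\quad(0\le\theta<1).
\]

\begin{Lemma}\label{Lgeo}
\begin{enumerate}
\item[(a)] The set $\cK$ is closed, convex, and stable under addition of $(0,0,\tP,0,0)$ with $\tP\ge0$. It contains the states \eqref{pure}, and $Z_*\in\Int\cK$.
\item[(b)] If $Z\in\cK$, then $|\vb|\le h$, $|\vm|\le d\le(h\tr\tS)^{1/2}$ and $\tS\ge h\vu\otimes\vu+ah^2\tI$. If moreover $\frac12\tr\tS=E(h,\vm)$, then $Z$ has the form \eqref{pure}.
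\item[(c)] There is $\kappa>0$ such that, for $0<\theta<\frac12$ and $w\in\R^2$,
\[
Z\in\cK_{2\theta},\quad|\phi|+|\beta|\le\kappa\theta,\quad\tT\ge\frac{2|w|^2}{\kappa\theta}\tI
\quad\Longrightarrow\quad Z+(\phi,w,\tT,\beta,|w|)\in\cK_\theta .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Letting $v\to0$ and taking convex combinations, we get $(1,0,0,\vB,0)\in\cC$ for $|\vB|\le1$. Hence $\cK$ contains \eqref{pure}. Since $r^{-2}g(rv)\to(0,0,v\otimes v,0,0)$ as $r\to\infty$, the cone contains $(0,0,\tP,0,0)$ for all $\tP\ge0$. Convexity of $\cK$ now follows from that of $h^2$.

If $z_*\notin\Int\cC$, some linear form $\ell\ne0$ is nonnegative on $\cC$ and vanishes at $z_*$. Then
\[
\ell(g(r\xi))=(c_0+c_3\cdot\xi)+r(c_1\cdot\xi+c_4)+r^2c_2:\xi\otimes\xi=0\qquad(0<r<1,\ |\xi|=1),
\]
which forces all coefficients $c_i$ of $\ell$ to vanish. Thus $z_*\in\Int\cC$ and $Z_*\in\Int\cK$.

(b) For $(h,\vm,\tM,\vb,d)\in\cC$ and $w\in\R^2$, set $\tM_w=\tM-\vm\otimes w-w\otimes\vm+hw\otimes w$. For every $r>0$,
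\[
|\vb|\le h,\qquad|\vm|\le d,\qquad\tM_w\ge0,\qquad d-\vb\cdot w\le rh+\frac{\tr\tM_w}{4r}.
\]
Indeed, these conditions define a closed convex cone, which contains each $g(v)$ because $|v|-w\cdot v/|v|\le|v-w|$. Take $\tM=\tS-ah^2\tI$. The choices $w=0$ and $w=\vu$ give the stated inequalities. If $\frac12\tr\tS=E$, then $\tM_\vu=0$ and $d\le\vb\cdot\vu\le|\vm|\le d$. This is \eqref{pure}.

(c) Let $Y=(\phi',w',\tT',\beta',|w'|)$ be the increment divided by $\theta$. By convexity it suffices to show $Z_*+Y\in\cK$. The point $Z_*+Y-a(M+\phi')^2\mathbf e$ is the sum of
\[
z_*+O(\kappa),\qquad\Big(\kappa,w',\frac{2w'\otimes w'}{\kappa},0,|w'|\Big),\qquad\Big(0,0,\tT'-\frac{2w'\otimes w'}{\kappa},0,0\Big).
\]
The first term lies in $\cC$ for small $\kappa$, and so does the third. The second lies in $\cC$ if $w'=0$, and otherwise equals $\frac\kappa2\big[g(2w'/\kappa)+(1,0,0,-w'/|w'|,0)\big]\in\cC$.
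\end{proof}

By (a), the sets $\cK_\theta$ are closed, convex and decreasing in $\theta$. They are stable under addition of nonnegative stresses, and $\cK_\theta\subset\Int\cK$ for $\theta>0$.

\subsection{Subsolutions}

We allow $\tS$ to be a measure in $(t,x)$, the other components being functions. Such a field \emph{takes values in} $\cK_\theta$ if its Lebesgue density does so a.e.\ and the singular part of $\tS$ is nonnegative. By Lebesgue's differentiation theorem, this holds if and only if all its mollifications take values in $\cK_\theta$. The property is therefore preserved under weak limits. Put
\[
L_1Z=\partial_th+\Div\vm,\qquad L_2Z=\partial_t\vm+\Div\tS+\gamma\vb-h\vf .
\]

Let $U_s$ have mass $M$ and finite energy. A \emph{subsolution} on $[s,T]$ or $[s,\infty)$, with datum $U_s$ and \emph{level} $\Lambda$, is a field $Z$ with values in $\cK$ such that:
\begin{itemize}
\item $L_1Z=0$ and $L_2Z=0$ in the sense of distributions, and $U=(h,\vm)$ is weakly continuous in $L^2\times L^{4/3}$ with $U(s)=U_s$;
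\item the time marginal of $\frac12\tr\tS$ has a density $e(t)$, bounded on bounded intervals;
\item the \emph{reserve} $\sigma$ is a.e.\ nonnegative, where
\[
\sigma(t)=\Lambda-W(t)-e(t),\qquad W(t)=\int_s^t\!\!\intO{(\gamma d-\vf\cdot\vm)}\dt' .
\]
\end{itemize}
Unless stated otherwise, subsolutions are defined on $[0,\infty)$ and have datum $U_0$. The \emph{gap} of a subsolution is
\[
\cG(t)=\Lambda-W(t)-\cE(U(t)).
\]
It is defined for every $t$ and is upper semicontinuous. By Lemma \ref{Lgeo}(b), $\cG\ge\sigma$ a.e. Thus a constant lower bound for $\sigma$ on an interval holds for $\cG$ at every point of its closure. In particular $\cG\ge0$.

A dissipative solution is a subsolution of level $E_0$. Conversely, a subsolution of the form \eqref{pure} is a weak solution satisfying \eqref{gei} with $\Lambda$ in place of $E_0$.

\subsubsection{Uniform bounds}

Lemma \ref{Lgeo}(b) gives $e(t)\le\Lambda+\int_s^t\|\vf\|_\infty(2Me)^{1/2}\dt'$. Hence $e$ is bounded on $[s,T]$ in terms of $\Lambda,M,T,\vf$. It follows that $h,\vb$ are bounded in $L^\infty_tL^2_x$ and $\vm,d$ in $L^\infty_tL^{4/3}_x$. By the equations, $U$ is uniformly Lipschitz in time with values in $C^1(\Omega)^*$.

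Consequently, a sequence of subsolutions with a common datum and convergent levels has a subsequence converging weakly to a subsolution. Along it, $U$ converges in $C_{\rm weak}$ and $W$ uniformly on bounded intervals. The subsolutions with given datum and level form a set closed under finite and countable convex combinations. On this set $\sigma$ is affine and $\cG$ is concave.

\subsubsection{Existence and restarting}

\begin{Lemma}\label{Lex}
For each $U_s$ there is a subsolution on $[s,\infty)$ of level $\cE(U_s)$. Consequently, a subsolution on $[0,\tau]$ can be continued to $[0,\infty)$, at the same level, so that $\sigma\ge\cG(\tau)$ on $(\tau,\infty)$.
\end{Lemma}

\begin{proof}
The second assertion follows by applying the first to $U(\tau)$. For the first we use a Lax--Friedrichs scheme with a force that brakes the fastest cells. This force will be needed again in Section \ref{Sloc}.

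Let $\cF_k(U)=(m_k,\ u_k\vm+ah^2e_k)$, $k=1,2$, and $E'(U)=(2ah-\frac12|\vu|^2,\vu)$. Define
\begin{align*}
E(V|U)&=E(V)-E(U)-E'(U)\cdot(V-U),\\
Q_k(V|U)&=Q_k(V)-Q_k(U)-E'(U)\cdot(\cF_k(V)-\cF_k(U)).
\end{align*}
For $V=(H,Hv)$, a computation gives
\begin{equation}\label{rel}
E(V|U)=\tfrac12H|v-\vu|^2+a(H-h)^2,\qquad \vQ(V|U)=E(V|U)\,v+a(H^2-h^2)(v-\vu).
\end{equation}
Since $|H^2-h^2|\le(H-h)^2+2H|H-h|$, we obtain
\begin{equation}\label{relb}
|\vQ(V|U)|\le\big(|v|+|v-\vu|+\sqrt{2aH}\big)E(V|U).
\end{equation}

Divide $\Omega$ into squares of side $1/N$. For $U$ constant on each square, write $U^{k\pm}=U(\cdot\pm e_k/N)$. Let $\vf_N,\gamma_N$ be the cell averages of $\vf,\gamma$, and let $N^{-1/2}\le\eta\le1$. Consider the ordinary differential system
\begin{equation}\label{scheme}
\partial_tU=\frac N2\sum_{k,\pm}\Big[\lambda(U^{k\pm}-U)\mp\big(\cF_k(U^{k\pm})-\cF_k(U)\big)\Big]+\big(0,\ h(\vf_N-\gamma_N\vB_N)-A\big),
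\end{equation}
where $\lambda=3\|\vu\|_\infty+(2a\|h\|_\infty)^{1/2}$ and
\[
\vB_N=\frac{\vu}{\max\{|\vu|,1/N\}},\qquad
A^0=\eta\,\frac{|\vu|^{N-1}\vu}{1+\|\vu\|_N^N},\qquad
A=A^0-h\,\frac{\intO{A^0}}{\intO h}.
\]
At time $s$ we prescribe the cell averages of $(h_s+1/N,\vm_s)$. By Jensen's inequality their energy is at most $\cE(U_s)+o(1)$ as $N\to\infty$. The right-hand side of \eqref{scheme} is locally Lipschitz for $h>0$, so a local solution $U_N$ exists. Multiplying by $E'(U)$ and using \eqref{relb}, we find that it satisfies
\begin{multline}\label{dlei}
\partial_tE(U)-\frac N2\sum_{k,\pm}\Big[\lambda\big(E(U^{k\pm})-E(U)\big)\mp\big(Q_k(U^{k\pm})-Q_k(U)\big)\Big]\\
\le(\vf_N-\gamma_N\vB_N)\cdot\vm-A\cdot\vu .
\end{multline}

We have $\intO A=0$, $\|A^0\|_1\le\eta$ and $\|A\|_1\le2\eta$. Moreover $\|\vu\|_\infty\le N^{2/N}\|\vu\|_N\le3\|\vu\|_N$. Distinguishing the cases $\|\vu\|_N\ge1$ and $\|\vu\|_N<1$, we get
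\[
\intO{A^0\cdot\vu}\ge\frac\eta6\big(\|\vu\|_\infty-3\big).
\]
Set $W_N(t)=\int_s^t\intO{(\gamma_N\vB_N-\vf_N)\cdot\vm_N}\dt'$. Integration of \eqref{dlei} and Gronwall's lemma show that $\cE(U_N)$ is bounded for $t\le T$, and that
\begin{equation}\label{dgei}
\cE(U_N(t))+W_N(t)+\frac\eta6\int_s^t\|\vu_N\|_\infty\dt'\le\cE(U_s)+C\eta+o(1).
\end{equation}
Here $C$ depends only on $T$, $M$, the coefficients and a bound for $\cE(U_s)$. In particular $\lambda$ is integrable in time. The first component of \eqref{scheme} gives $\partial_th\ge-2N\lambda h$, so $h_N$ stays away from zero on bounded intervals and $U_N$ is global. Since $\|h_N\|_\infty\le N\|h_N\|_2$, we also have
\begin{equation}\label{visc}
\frac1N\int_s^T\lambda\dt\le CN^{-1/2}.
\end{equation}

Against a smooth test function, the terms of \eqref{scheme} containing $\lambda$ are $O(\lambda/N)$. By \eqref{visc} they vanish in the limit, and the Arzel\`a--Ascoli argument gives a subsequence of $U_N$ converging in $C_{\rm weak}$ on bounded intervals. The fields
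\begin{equation}\label{ZN}
Z_N=(h_N,\ \vm_N,\ h_N\vu_N\otimes\vu_N+ah_N^2\tI,\ h_N\vB_N,\ \vB_N\cdot\vm_N)
\end{equation}
lie within $Ch_N/N$ of $\cK$: where $|\vu_N|<1/N$, compare with $(h_N,0,ah_N^2\tI,h_N\vB_N,0)$. For $\eta=N^{-1/2}$, a weak limit of $Z_N$ is therefore a subsolution of level $\cE(U_s)$.
\end{proof}

We can now state the central result of this section.

\begin{Proposition}\label{P}
Let $s\ge0$ and $\Lambda\ge E_0$. Suppose that for every $\tau>s$ some subsolution of level $\Lambda$ has $\cG(\tau)>0$. Then there are infinitely many subsolutions of level $\Lambda$ which have the form \eqref{pure} for $t>s$ and are strictly admissible after time $s$. Any two of them have different velocities on $(s,\tau)$, for every $\tau>s$.
\end{Proposition}

A subsolution of level $E_0$, regarded at level $E_0+\ep$, has $\cG\ge\ep$. Thus Lemma \ref{Lex} and Proposition \ref{P} with $s=0$ imply Theorem \ref{T1}. In the rest of the section we prove the proposition. Its hypothesis is in force, and all subsolutions have level $\Lambda$.

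\subsection{Regularization}

We first remove the vacuum and then mollify. The resulting errors will be absorbed in the stress. Let $\Delta^{-1}$ be the inverse Laplacian on functions of zero mean, extended by zero on constants. For a vector field $F$ put
\[
\cR F=\nabla\psi+\nabla^t\psi-(\Div\psi)\tI,\qquad\psi=\Delta^{-1}F.
\]
This tensor is symmetric and traceless, and $\Div\cR F=F-\intO F$. The operator $\cR$ is bounded from $L^r$ to $W^{1,r}$ for $1<r<\infty$. For a function $p\ge0$ put
\[
\tD[p]=\operatorname{diag}\Big(\operatorname*{ess\,sup}_{x_1}p,\ \operatorname*{ess\,sup}_{x_2}p\Big),\qquad[p]=\intO{\tr\tD[p]}.
\]
Then $\Div\tD[p]=0$ and $\tD[p]\ge p\tI$. The quantity $[p]$ is subadditive and $[p]\le2\|p\|_{W^{1,1}}$. Applying this to $|w|^2$ and to $|\tP|^{4/3}$, and using H\"older's inequality, we get
\begin{equation}\label{mixed}
\big[|w|^2\big]\le C\|w\|_2\|w\|_{W^{1,2}},\qquad\big[|\tP|\big]\le C\|\tP\|_{4/3}^{1/4}\|\tP\|_{W^{1,4/3}}^{3/4}.
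\end{equation}
Given $\theta$, $w$ and a field $F$ of zero mean, we shall use
\begin{equation}\label{stress}
p=|\cR F|+\frac{2|w|^2}{\kappa\theta},\qquad\tT=\tD-\cR F,\qquad\text{where }\tD\ge\tD[p],\quad\Div\tD=0 .
\end{equation}
Then $\Div\tT=-F$, and $\tT$ satisfies the condition of Lemma \ref{Lgeo}(c).

\begin{Lemma}\label{Lvac}
There is a subsolution with the following properties for all $s<\tau<T<\infty$. Its reserve has a positive lower bound on $(\tau,\infty)$. On $(\tau,T)\times\Omega$ it takes values in $\cK_\theta$ for some $\theta=\theta(\tau,T)>0$.
\end{Lemma}

\begin{proof}
Fix $s<\tau<T$. By Lemma \ref{Lex} there is a subsolution $Z$ with $\sigma\ge\sigma_0>0$ on $(\tau,\infty)$. For small $\delta>0$ and $t\in[\tau,T]$, set $\theta=\delta(t-\tau)^2$ and
\begin{gather*}
w=2\theta'\nabla\Delta^{-1}h+\int_\tau^t\!\!\intO{(2\theta'\vm+2\theta M\vf)}\dt',\qquad
F=\partial_tw-2\theta'\vm-2\theta M\vf,\\
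Z'=(1-2\theta)Z+2\theta Z_*+(0,w,\tT,0,|w|).
\end{gather*}
Here $F$ has zero mean, and $\tT$ is given by \eqref{stress} with $\tD=\tD[p]$. Put $Z'=Z$ for $t\le\tau$. The height and momentum are weakly continuous at $\tau$, and
\[
L_1Z'=2\theta'(M-h)+\Div w=0,\qquad L_2Z'=F+\Div\tT=0.
\]
By Lemma \ref{Lgeo}(c), $Z'$ takes values in $\cK_{\theta(t)}$ for $\tau<t<T$.

Using $\partial_th=-\Div\vm$ and the uniform bounds, we get $\|w\|_{W^{1,2}}\le C\delta(t-\tau)$ and $\|F\|_{4/3}\le C\delta$. Hence $[p]\le C\delta$ by \eqref{mixed}, and the reserve changes by $O(\delta)$. For small $\delta$ it is at least $\sigma_0/2$ on $(\tau,T)$. Lemma \ref{Lex} continues $Z'$ beyond $T$ with the same lower bound.

Let $Z'_n$ be the subsolution so obtained for $\tau=s+1/n$, $T=s+n+1$. Then $\sum_{n\ge1}2^{-n}Z'_n$ has the required properties.
\end{proof}

\begin{Lemma}\label{Lreg}
There is a subsolution $\widehat Z$ which, in $(s,\infty)\times\Omega$, is continuous with values in $\Int\cK$ and has smooth $h$ and $\tr\tS$. Its reserve has a positive lower bound on $(\tau,\infty)$ for each $\tau>s$.
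\end{Lemma}

\begin{proof}
Let $Z$ be given by Lemma \ref{Lvac}. For $j\in\mathbb Z$, put $t_j=s+2^j$ and $I_j=(t_{j-1},t_{j+1})$. Take a partition of unity $\chi_j\in C_c^\infty(I_j)$ on $(s,\infty)$. Choose constants $0<\sigma_j\le\sigma_{j+1}\le1$ with $\sigma\ge\sigma_j$ on $(t_{j-1},\infty)$. Choose also a continuous function $\theta:(s,\infty)\to(0,\frac14)$ such that, on each $I_j\times\Omega$, $Z$ takes values in $\cK_{2\sup_{I_j}\theta}$. A superscript $j$ denotes mollification in $(t,x)$ at a scale $\ep_j<\dist(\operatorname{supp}\chi_j,\partial I_j)$, to be fixed below.

\emph{Step 1: the total force.} Errors in the total momentum must not accumulate in time. To remove them, consider the linear map
\[
\Theta_j(\phi,\beta)=\int_{I_j}\intO{(\phi\vf-\gamma\beta)}\dt\in\R^2
\]
on pairs $(\phi,\beta)\in C_c^\infty(I_j\times\Omega;\R\times\R^2)$ with $\intO\phi=0$ for all $t$. Its range is closed. Since $h^j-h$ has zero mean, approximation shows that the range contains
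\[
c_j=\int_{I_j}\intO{\chi_j\big((h^j-h)\vf-\gamma(\vb^j-\vb)\big)}\dt .
\]
A fixed linear right inverse gives $(\phi_j,\beta_j)$ with $\Theta_j(\phi_j,\beta_j)=-c_j$. As $\ep_j\to0$ we have $c_j\to0$, so $\phi_j,\beta_j$ tend to zero with all derivatives.

\emph{Step 2: the corrections.} Define
\begin{gather*}
w_j=V_j(t)-\nabla\Delta^{-1}\big(\chi_j'(h^j-h)+\partial_t\phi_j\big),\qquad Y_j=\chi_j(Z^j-Z)+(\phi_j,w_j,0,\beta_j,0),\\
F_j=L_2Y_j=\chi_j'(\vm^j-\vm)+\chi_jL_2Z^j+\partial_tw_j+\gamma\beta_j-\phi_j\vf .
\end{gather*}
The function $V_j\in C^1$ is determined by $\intO{F_j}=0$ and $V_j(t_{j-1})=0$. Integrating $L_2Y_j$ over $I_j\times\Omega$ gives $V_j(t_{j+1})=c_j+\Theta_j(\phi_j,\beta_j)=0$. Thus $Y_j$ has compact support in $I_j\times\Omega$. By construction $L_1Y_j=0$.

Let $\ep_j\to0$ with $j$ fixed. On $\operatorname{supp}\chi_j$ we have $U^j\to U$ in $C_{\rm weak}(L^2\times L^{4/3})$. The commutator
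\[
L_2Z^j=\gamma\vb^j-(\gamma\vb)^j+(h\vf)^j-h^j\vf
\]
tends to zero in $L^\infty_tL^2_x$, by uniform continuity of $\gamma$ and $\vf$. Hence $V_j\to0$ in $C^1$. Since $\partial_t(h^j-h)=-\Div(\vm^j-\vm)$, it follows that $w_j\rightharpoonup0$ in $W^{1,2}$ and $F_j\rightharpoonup0$ in $L^{4/3}$, boundedly and uniformly in $t$. By Rellich's theorem and \eqref{mixed}, $[|w_j|^2]$ and $[|\cR F_j|]$ tend to zero uniformly in $t$.

Put $\alpha_j=c\,2^{-|j|}\sigma_{j-1}$, with a small absolute constant $c$. We fix $\ep_j$ so that $|\phi_j|+|\beta_j|\le\kappa\theta/2$ and, for all $t\in I_j$,
\begin{gather}
\big[|\cR F_j|\big]+\frac{[|w_j|^2]}{\kappa\theta}+\chi_j|W^j-W|+\big\|\chi_j(U^j-U)+(\phi_j,w_j)\big\|_{W^{-2,2}}\le\alpha_j,\label{sm1}\\
\int_{I_j}\intO{(1+\gamma+|\vf|)\big(\chi_j|d^j-d|+\chi_j|\vm^j-\vm|+|w_j|\big)}\dt\le\alpha_j.\label{sm2}
\end{gather}

\emph{Step 3: summation.} Let $\phi,\beta,w,F$ be the sums over $j$, which are locally finite in $(s,\infty)$. The unmollified terms cancel because $\sum\chi_j=1$. Thus $w$ is $C^1$, and $F$ and the function $p$ of \eqref{stress} are continuous. Choose a smooth $\tD=\operatorname{diag}(r_1(t,x_2),r_2(t,x_1))\ge\tD[p]$ with $\intO{\tr\tD}\le[p]+\alpha_j$ on $[t_j,t_{j+1}]$. With $\tT$ from \eqref{stress}, set
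\[
\widehat Z=Z\quad(t\le s),\qquad\widehat Z=\sum_j\chi_jZ^j+(\phi,w,\tT,\beta,|w|)\quad(t>s).
\]
For $t>s$ this field has the stated regularity, since $\cR F$ is traceless, and $L_1\widehat Z=0$, $L_2\widehat Z=0$. By Lemma \ref{Lgeo}(c) it lies in $\cK_{\theta(t)}\subset\Int\cK$.

On $\operatorname{supp}\chi_k$ we have $e^k\le\Lambda-W^k-\sigma_k$. By \eqref{sm1} and \eqref{sm2}, the reserve of $\widehat Z$ on $[t_j,t_{j+1}]$ is at least
\[
\sigma_j-C\sum_{k\le j+1}\alpha_k\ge(1-3Cc)\sigma_j\ge\sigma_j/2,
\]
where $C$ is an absolute constant. Together with \eqref{sm2}, this also bounds the energy as $t\downarrow s$. The last term of \eqref{sm1} then shows that $\widehat U(t)\rightharpoonup U(s)$. Hence the equations hold across $t=s$.
\end{proof}

\subsection{Convex integration}\label{Sci}

\subsubsection{The energy flux}

The reserve $\sigma$ of $\widehat Z$ is $C^1$ on $(s,\infty)$. The function
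\[
\omega(t)=\int_s^t\exp(s-r)\inf_{r'\ge r}\sigma(r')\,\mathrm dr
\]
is $C^1$ there, with $\omega'>0$ and $0<\omega<\sigma$. Adding $(\sigma-\omega)\tI$ to the stress, we may assume that the reserve equals $\omega$ for $t>s$. The field remains continuous and in $\Int\cK$, and $\tr\tS$ is $C^1$. Introduce a further unknown $\vq\in\R^2$ and put
\[
L_3(Z,\vq)=\tfrac12\partial_t\tr\tS+\Div\vq+\gamma d-\vf\cdot\vm .
\]
The continuous field $\widehat\vq=-\nabla\Delta^{-1}L_3(\widehat Z,0)$ satisfies $L_3(\widehat Z,\widehat\vq)=-\omega'$.

From now on $h>0$ is the height of $\widehat Z$ and is kept fixed. We describe the other unknowns by $\zeta=(\zeta_1,\dots,\zeta_5)\in\R^{10}$, through
\begin{equation}\label{zeta}
(\vm,\ \tS-ah^2\tI,\ \vb,\ d,\ \vq-2ah\vm)=h\zeta,
\end{equation}
and write $\widehat\zeta$ for the field corresponding to $(\widehat Z,\widehat\vq)$. Let
\[
G(v)=(v,\ v\otimes v,\ v/|v|,\ |v|,\ \tfrac12|v|^2v),\qquad v\ne0.
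\]
If $\zeta=G(\vu)$, then $Z$ has the form \eqref{pure}, $\vq=\vQ(U)$, and $L_3$ is the left-hand side of \eqref{lei}.

We claim that $\widehat\zeta$ takes values in the interior of the convex hull of $G(\R^2\setminus\{0\})$. For any $\zeta$ in the closed convex hull,
\[
(1-r^{-3})\zeta+r^{-3}G(rv)\to\zeta+(0,0,0,0,\tfrac12|v|^2v)\qquad\text{as }r\to\infty.
\]
So the last component is unrestricted, and the closed convex hull is $\{\zeta:(1,\zeta_1,\dots,\zeta_4)\in\cC\}$. A convex subset of $\R^{10}$ and its closure have the same interior, and the claim follows.

\subsubsection{Oscillatory lemma}

Fix a slab $P=[t_j,t_{j+1}]\times\Omega$. By the claim and compactness, there is a finite set $K\subset G(\R^2\setminus\{0\})$ such that $\widehat\zeta(P)\subset\Int\Pi$, where $\Pi$ is the convex hull of $K$. Note that $K\subset\partial\Pi$, because $\tr\zeta_2\ge|\zeta_1|^2$ on $\Pi$, with equality on $K$.

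Let $X_0$ be the set of continuous $\zeta:P\to\Int\Pi$ which equal $\widehat\zeta$ near $t=t_j$ and $t=t_{j+1}$, and for which
\[
L_1Z=0,\qquad L_2Z=0,\qquad L_3(Z,\vq)=-\mu(t)
\]
with some continuous $\mu>\omega'/2$. In particular $\widehat\zeta\in X_0$.

\begin{Lemma}\label{Losc}
For each $\zeta\in X_0$ there are $\zeta^n\in X_0$ with $\zeta^n\rightharpoonup\zeta$ in $L^2(P)$ and
\[
\liminf_{n\to\infty}\int_P|\zeta^n-\zeta|^2\dx\dt\ge c\int_P\dist^2(\zeta,K)\dx\dt,
\]
where $c>0$ depends only on $K$.
\end{Lemma}

\begin{proof}
We choose segments as in \cite{DS}. Write $y\in\Int\Pi$ as a convex combination $\sum_i\lambda_iG(v_i)$ of the points of $K$, with $\lambda_1$ the largest weight. Choose $i$ maximizing $\lambda_i|G(v_i)-G(v_1)|$, and put $\Xi=\frac12\lambda_i(G(v_i)-G(v_1))$. Then
\[
y\pm2\Xi\in\Pi,\qquad|\Xi|\ge\dist(y,K)/(2\,\#K).
\]
By convexity, the segment $[y-\Xi,y+\Xi]$ is at distance at least $\frac12\dist(y,\partial\Pi)$ from $\partial\Pi$.

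By uniform continuity we can thus divide $P$ into finitely many small boxes, each with a vector $\Xi=r(G(v)-G(v'))$, $v\ne v'$, having two properties. Throughout the box, $|\Xi|\ge c\dist(\zeta,K)$, and $\zeta+[-1,1]\Xi$ stays in a compact subset of $\Int\Pi$. In each box take a smooth cutoff $0\le\chi\le1$, supported in its interior and equal to $1$ on half of its volume. Write $v-v'=\nu\xi^\perp$ with $|\xi|=1$, and let $\vartheta=\xi\cdot(x-tv)$. Define the perturbation by
\[
\widetilde\vm=\frac{r\nu}{n}\nabla^\perp(h\chi\sin n\vartheta),\qquad
(\widetilde\tS,\ \widetilde\vb,\ \widetilde d,\ \widetilde\vq-2ah\widetilde\vm)=h\chi\,(\Xi_2,\Xi_3,\Xi_4,\Xi_5)\cos n\vartheta,
\]
and sum over the boxes. Then $\Div\widetilde\vm=0$, and $\zeta$ changes by $\chi\Xi\cos n\vartheta+O(1/n)$.

Consider the residuals
\[
F_n=\partial_t\widetilde\vm+\Div\widetilde\tS+\gamma\widetilde\vb,\qquad
R_n=\tfrac12\partial_t\tr\widetilde\tS+\Div\widetilde\vq+\gamma\widetilde d-\vf\cdot\widetilde\vm .
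\]
Their terms of order $n$ cancel, because
\[
(\partial_t+v\cdot\nabla)\vartheta=(\partial_t+v'\cdot\nabla)\vartheta=0,\qquad\Div(ah\widetilde\vm)=\nabla(ah)\cdot\widetilde\vm.
\]
In each box, $F_n$, $R_n$ and $\widetilde\vb$ are therefore fixed continuous functions times $\cos n\vartheta$, up to $O(1/n)$. They tend to zero weakly in $L^4(\Omega)$, uniformly in $t$.

Put $\beta_n(t)=\intO{\gamma\widetilde\vb}\big/\intO\gamma$, with $\beta_n=0$ if $\gamma\equiv0$. Then $F_n-\gamma\beta_n$ has zero mean. Replace $\widetilde\vb$, $\widetilde\tS$, $\widetilde\vq$ and $\mu$ by
\[
\widetilde\vb-\beta_n,\qquad\widetilde\tS-\cR(F_n-\gamma\beta_n),\qquad\widetilde\vq-\nabla\Delta^{-1}R_n,\qquad\mu-\intO{R_n}.
\]
Since $\cR$ is traceless, all three equations now hold exactly. These corrections are continuous and vanish near $t_j$ and $t_{j+1}$. They tend to zero uniformly, as $\cR$ and $\nabla\Delta^{-1}$ are compact from $L^4$ to $C(\Omega)$. The resulting $\zeta^n$ belongs to $X_0$ for large $n$, and the estimate follows from $\cos^2n\vartheta\rightharpoonup\frac12$.
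\end{proof}

\subsubsection{Proof of Proposition \ref{P}}

The weak closure $X$ of $X_0$ in $L^2(P)$ is a compact metrizable space. The norm is lower semicontinuous on $X$, so its points of continuity are dense by Baire's theorem. At such a point $\zeta$, weak convergence in $X$ implies strong convergence. Approximate $\zeta$ by elements of $X_0$, apply Lemma \ref{Losc} to each, and take a diagonal sequence converging weakly to $\zeta$. Both sequences converge strongly, whence $\zeta\in K$ a.e. The field $\widehat\zeta$ is a limit of continuity points and is not $K$-valued. Hence $X$ contains infinitely many distinct elements $G(\vu^{j,i})$, $i\in\mathbb N$.

Fix $i$, and replace $\widehat\zeta$ by $G(\vu^{j,i})$ in every slab with $j\ge-n$. The resulting field satisfies
\begin{equation}\label{final}
L_1Z=0,\qquad L_2Z=0,\qquad L_3(Z,\vq)\le-\omega'/2\qquad\text{in }\mathcal D'((s,\infty)\times\Omega).
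\end{equation}
Indeed, these relations hold when elements of $X_0$ are inserted, and they pass to weak limits. The reserve equals $\omega>0$ on $(s,t_{-n})$ and increases afterwards by \eqref{final}. So the field is a subsolution and obeys the uniform bounds.

Letting $n\to\infty$, we obtain a subsolution in which all slabs have been replaced. It has the form \eqref{pure} for $t>s$ and satisfies \eqref{final}. On each slab its velocity takes finitely many values, all nonzero. Different indices $i$ give different velocities on every slab. This proves Proposition \ref{P}, and with it Theorem \ref{T1}. \qed

\section{Dissipative solutions}\label{S3}

We now dispense with the additional energy $\ep$.

\begin{Theorem}\label{T2}
Assume \eqref{coef} and \eqref{data}. Then there exists a dissipative weak solution on $[0,\infty)$. Moreover, there is $T^*\in[0,\infty]$ with the following properties.
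\begin{enumerate}
\item[(i)] Any two dissipative solutions coincide at all times $t\le T^*$ at which both are defined. For $t<T^*$ they satisfy \eqref{gei} with equality, and $(h,\sqrt h\,\vu)$ is strongly continuous in $L^2$.
\item[(ii)] They satisfy \eqref{lei} with equality on every open interval $J\subset(0,T^*)$ such that $h,\vu\in L^\infty(J\times\Omega)$.
\item[(iii)] If $T^*<\infty$, there are infinitely many dissipative solutions on $[0,\infty)$ which are strictly admissible after time $T^*$ and pairwise different on $(T^*,\tau)$ for every $\tau>T^*$.
\end{enumerate}
\end{Theorem}

In particular, uniqueness on $[0,T)$ holds if and only if every dissipative solution satisfies the energy equality on $[0,T)$. This is the counterpart of \cite[Theorem 1.1]{Ar}.

\subsection{Existence and the branching time}

We shall use the following fact:
\begin{equation}\label{RR}
U_n\rightharpoonup U,\quad\limsup\cE(U_n)\le\cE(U)<\infty\quad\Longrightarrow\quad(h_n,\sqrt{h_n}\,\vu_n)\to(h,\sqrt h\,\vu)\ \text{ in }L^2 .
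\end{equation}
Indeed, the kinetic and the potential energy are each lower semicontinuous, so each converges. Hence $h_n\to h$ in $L^2$. Any weak limit $y$ of $\sqrt{h_n}\,\vu_n$ satisfies $\sqrt h\,y=\vm$ and $\|y\|_2\le\|\sqrt h\,\vu\|_2$. Thus $y=\sqrt h\,\vu$, and convergence of the norms gives \eqref{RR}.

Define, with $\inf\emptyset=\infty$,
\[
T^*=\inf\{t\ge0:\ \cG(t)>0\ \text{for some subsolution of level }E_0\}.
\]
Subsolutions of level $E_0$ exist by Lemma \ref{Lex}. On $[0,T^*)$ each of them has $\cG=0$, and therefore $e=\cE(U)$ a.e. By Lemma \ref{Lgeo}(b), its stress has no singular part there and it has the form \eqref{pure}. So it is a weak solution on $[0,T^*)$ satisfying the energy equality. Strong continuity follows from \eqref{RR}.

If two such subsolutions had different values of $U$ at some $t<T^*$, their average would have $\cG(t)>0$, by strict convexity of $\cE$. Thus they agree before $T^*$, and at a finite $T^*$ by weak continuity. By Lemma \ref{Lex}, this applies also to dissipative solutions defined on a bounded interval. We have proved (i), as well as existence when $T^*=\infty$.

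Let $T^*<\infty$ and $\tau>T^*$. Some subsolution has a positive gap before $\tau$, and restarting it by Lemma \ref{Lex} gives $\cG(\tau)>0$. Thus Proposition \ref{P} applies with $s=T^*$ and $\Lambda=E_0$. The subsolutions it provides have the form \eqref{pure} after $T^*$ by construction, and before $T^*$ by the preceding argument. They are dissipative weak solutions. This proves (iii) and completes the proof of existence.

\subsection{The local energy balance before branching}\label{Sloc}

We prove (ii). Let $U$ be the solution on $[0,T^*)$ and $Z$ the corresponding field \eqref{pure}. Fix $[\tau_0,\tau_1]\subset J$ and $0\le\varphi\in C_c^\infty((\tau_0,\tau_1)\times\Omega)$. By weak continuity, the bounds on $h,\vu$ hold at every time of $[\tau_0,\tau_1]$. By (i), the function
\[
\Psi(t)=\intO{E(U(t))\varphi(t)}-\int_{\tau_0}^t\!\intO{\Big(E(U)\partial_t\varphi+\vQ(U)\cdot\nabla\varphi+(\vf\cdot\vm-\gamma|\vm|)\varphi\Big)}\dt'
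\]
is continuous. It suffices to show $\Psi(\tau_1)\le\Psi(\tau_0)$. The left-hand side of \eqref{lei} is then a nonpositive measure, and it vanishes by the global energy equality.

\emph{Step 1: stability on subintervals.} For $\ep>0$, let $\Gamma_\ep(t)$ be the supremum of $\cG(t)$ over all subsolutions of level $E_0+\ep$. Then $\Gamma_\ep\ge\ep$, and $\Gamma_\ep$ is nondecreasing by Lemma \ref{Lex}. Since $\tau_1<T^*$, compactness of subsolutions and lower semicontinuity of $\cE$ give
\begin{equation}\label{Gam}
\Gamma_\ep(\tau_1)\to0\qquad\text{as }\ep\to0.
\end{equation}
Assume $\Gamma_\ep(\tau_1)\le1$. The sets
\[
J_\rho=\{t\in[\tau_0,\tau_1]:\ \rho<\Gamma_\ep(t)\le2\rho\},\qquad\rho=2^{-k},\ k\ge1,
\]
divide $[\tau_0,\tau_1]$ into finitely many intervals, possibly degenerate. Fix $t'<t''$ in one $J_\rho$. We claim:
\begin{equation}\label{stab}
\text{every subsolution on $[t',t'']$ with datum $U(t')$ and level $\cE(U(t'))+\rho$ has }\cG\le4\rho .
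\end{equation}
Extend such a subsolution by $Z$ on $[0,t']$. By the energy equality, the result $Z^1$ has level $E_0+\rho$ and the same gap $\cG^1$ on $[t',t'']$. Since $\Gamma_\ep(t')>\rho$, Lemma \ref{Lex} provides a subsolution $Z^2$ of level $E_0+\ep$ with reserve at least $\rho$ after $t'$. This reserve covers the additional energy of $Z^1$, which is used only after $t'$. So $\frac12(Z^1+Z^2)$ is a subsolution on $[0,t'']$ of level $E_0+\ep$. On $[t',t'']$ its gap is at least $\frac12(\cG^1-\rho+\ep+\cG^2)\ge\frac12\cG^1$, and at most $\Gamma_\ep\le2\rho$. This proves \eqref{stab}.

Below, constants do not depend on $\ep,\rho,t',t''$ or $N$.

\emph{Step 2: approximations with controlled speed.} Run the scheme \eqref{scheme} on $[t',t'']$ from $U(t')$, now with $\eta>0$ independent of $N$. The force $A$ does not vanish in the limit, but it is the divergence of a small nonnegative stress. To see this, let $\overline A_k=\int_0^1A_k\,\mathrm dx_k$ and define
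\begin{align*}
\tP_{kk}&=\int_0^{x_k}(A_k-\overline A_k)\,\mathrm dx_k'+2\int_0^1|A_k|\,\mathrm dx_k'+2\|A\|_1,\qquad k=1,2,\\
\tP_{12}=\tP_{21}&=\int_0^{x_2}\overline A_1\,\mathrm dx_2'+\int_0^{x_1}\overline A_2\,\mathrm dx_1'.
\end{align*}
Since $A$ has zero mean, $\tP$ is periodic. Moreover $\Div\tP=A$, $\tP_{kk}\ge|\tP_{12}|$, and $\intO{\tr\tP}\le C\eta$.

Add $\tP$ to the stress in \eqref{ZN} and pass to the limit along a subsequence, as in Lemma \ref{Lex}. We obtain a subsolution $\overline Z$ of level $\cE(U(t'))+C_0\eta$, where we may take $C_0\ge1$ larger than the constant in \eqref{dgei}. Choose $\eta=\rho/C_0$ and apply \eqref{stab} to $\frac12(\overline Z+Z)$. With the work terms measured from $t'$, this gives
\[
\cE\Big(\frac{\overline U+U}2(t)\Big)\ge\cE(U(t'))-\frac{\overline W(t)+W(t)}2-3\rho .
\]
Combine this with \eqref{dgei}, the energy equality for $U$, and lower semicontinuity of $\cE$ along arbitrary convergent sequences of times. For large $N$ and all $t\in[t',t'']$ we find
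\[
\frac{\cE(U_N(t))+\cE(U(t))}2-\cE\Big(\frac{U_N+U}2(t)\Big)+\frac\eta{12}\int_{t'}^t\|\vu_N(r)\|_\infty\,\mathrm dr\le5\rho .
\]
The energy terms on the left add up to
\[
\frac14\intO{\Big(\frac{hh_N}{h+h_N}|\vu_N-\vu|^2+a(h_N-h)^2\Big)}.
\]
Consequently,
\begin{equation}\label{close}
\sup_{[t',t'']}\intO{\Big(\min\{h,h_N\}|\vu_N-\vu|^2+(h_N-h)^2\Big)}\le C\rho,\qquad\int_{t'}^{t''}\|\vu_N\|_\infty\dt\le C.
\end{equation}

\emph{Step 3: comparison of the fluxes.} We have
\[
|\vm_N-\vm|\le\min\{h,h_N\}|\vu_N-\vu|+|h_N-h|^{1/2}\big(\sqrt{h_N}|\vu_N|+\sqrt h|\vu|\big).
\]
Hence \eqref{close} gives $\|U_N-U\|_1\le C\rho^{1/4}$ on $[t',t'']$. For large $N$ it follows that $|W_N-W|\le C\rho^{1/4}$, and then $\cE(U_N)-\cE(U)\le C\rho^{1/4}$ by \eqref{dgei}. As $E'(U)$ is bounded, the function $D_N=E(U_N|U)+|U_N-U|$ satisfies
\[
\sup_{[t',t'']}\|D_N\|_1\le C\rho^{1/4}.
\]
Expanding about the bounded state $(h,\vu)$ and using \eqref{rel}, we get
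\[
|E(U_N)-E(U)|+|\cF_k(U_N)-\cF_k(U)|\le CD_N,\qquad|\vQ(U_N)-\vQ(U)|\le C(1+|\vu_N|)D_N .
\]
By the second bound in \eqref{close}, $\int_{t'}^{t''}\|\vQ(U_N)-\vQ(U)\|_1\dt\le C\rho^{1/4}$.

Now multiply \eqref{dlei} by $\varphi$, integrate over $[t',t'']\times\Omega$, and move the differences onto $\varphi$. The terms with $\lambda$ tend to zero by \eqref{visc}. Since $A^0\cdot\vu_N\ge0$, we have $-A\cdot\vu_N\le\eta|\vm_N|/M$. Replacing $U_N$ by $U$ with the above estimates and letting $N\to\infty$, we obtain
\[
\Psi(t'')-\Psi(t')\le C\rho^{1/4}.
\]
By continuity this extends to the endpoints of $J_\rho$. Summation over the dyadic numbers $\rho<\Gamma_\ep(\tau_1)$ gives $\Psi(\tau_1)-\Psi(\tau_0)\le C\Gamma_\ep(\tau_1)^{1/4}$. By \eqref{Gam}, this proves (ii) and completes the proof of Theorem \ref{T2}. \qed

\subsection{A datum without entropy solutions}

The hypothesis of boundedness in Theorem \ref{T2}(ii) cannot simply be omitted. The example below is unique because it is approximated very rapidly by Lipschitz solutions. For related uniqueness results for incompressible flows see \cite{Ga,Ar}. A failure of integrability of the flux is anticipated in \cite[Section 1.4]{DW}.

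\begin{Theorem}\label{T3}
Let $\gamma\ge0$ be constant and $\vf=0$. There is a finite energy datum with $h_0=1$ for which $T^*=\infty$ and the unique dissipative solution satisfies $\intO{|\vQ(U(t))|}=\infty$ for every $t\ge0$. Thus no dissipative solution with this datum satisfies the local energy inequality on any time interval.
\end{Theorem}

\begin{proof}
Let $\ell_0=0$. Choose inductively smooth periodic functions $\psi_k(x_2)\ge0$ with
\[
\|\psi_k\|_3\ge k,\qquad\|\psi_k\|_2\le2^{-k}\exp(-k\ell_{k-1}),\qquad\ell_k=\ell_{k-1}+\|\psi_k'\|_\infty .
\]
Put $v_k=\sum_{i\le k}\psi_i$, $v=\lim v_k\in L^2\setminus L^3$, and $\vu_0=(v,0)$.

The Lipschitz field $\vu^k=((v_k-\gamma t)_+,0)$ satisfies $\Div\vu^k=0$, $\vu^k\cdot\nabla\vu^k=0$ and $\partial_t\vu^k=-\gamma\vB^k$. Here $\vB^k=(1_{\{v_k>\gamma t\}},0)$ obeys \eqref{coul} with respect to $\vu^k$. For any dissipative solution consider, as in \cite[Section 3]{FGS}, the relative energy
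\[
\cE_k=\intO{\Big(\tfrac12h|\vu-\vu^k|^2+a(h-1)^2\Big)}.
\]
Test \eqref{mom} with $\vu^k$ and \eqref{mass} with $\frac12|\vu^k|^2$, which is justified by mollification. Together with \eqref{gei} and conservation of mass, this gives
\[
\cE_k(\tau)\le\cE_k(0)-\int_0^\tau\!\!\intO{h\Big(\gamma(\vB-\vB^k)+(\vu-\vu^k)\cdot\nabla\vu^k\Big)\cdot(\vu-\vu^k)}\dt .
\]
By \eqref{coul}, $(\vB-\vB^k)\cdot(\vu-\vu^k)\ge0$. Gronwall's lemma yields
\[
\cE_k(\tau)\le\tfrac12\|v-v_k\|_2^2\exp(2\ell_k\tau)\le4^{-k}\exp\big(2\ell_k(\tau-k)\big)\to0\qquad\text{as }k\to\infty.
\]
Hence $h=1$ and $\vu=((v-\gamma t)_+,0)$. By Theorem \ref{T2}(iii), $T^*=\infty$. Finally, $(v-\gamma t)_+\notin L^3$ for every $t$.
\end{proof}

\section{Concluding remarks}

\emph{Data that branch at once.} Suppose that one dissipative solution, even a local one, satisfies \eqref{gei} strictly at arbitrarily small times. This happens when it contains an energy dissipating shock from the outset. Then $T^*=0$. Theorem \ref{T2} gives infinitely many global dissipative solutions satisfying \eqref{lei} on all of $(0,\infty)$, and they attain the datum strongly by \eqref{RR}.

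If $\vf$ does not depend on time, the data with $T^*=0$ are dense for the $L^2$ distance of $(h_0,\sqrt{h_0}\,\vu_0)$. Indeed, for a solution $U$ from Theorem \ref{T1}, the left-hand side of \eqref{gei} agrees a.e.\ with a strictly decreasing function. So for a.e.\ $\tau$, the shifted solution $U(\tau+\cdot)$ is dissipative for the datum $U(\tau)$ and satisfies \eqref{gei} strictly at arbitrarily small times. By \eqref{RR}, these data converge to $U_0$ as $\tau,\ep\to0$. In the frictionless case, density of such data is known from \cite{CVY,BM}.

\emph{Variable pressure coefficient.} The existence theorem of \cite{FGS} allows $a=a(x)\ge0$, for which \eqref{gei} is no longer the natural energy balance. Our construction covers $a\in C^1(\Omega)$, $a\ge0$, as well. Take $\widehat Z$ from the proof of Theorem \ref{T1} for a constant $a_0>\max a$. Then also $\widehat Z-a(x)h^2\mathbf e\in\Int\cC$, and Section \ref{Sci} applies with $a(x)$ in \eqref{zeta}. The height is unchanged, and \eqref{final} still bounds $e$. This yields infinitely many global weak solutions whenever $0\le h_0\in L^2$, $h_0\not\equiv0$ and $h_0|\vu_0|^2\in L^1$.

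\emph{What remains open.} We do not prove that the energy flux is integrable up to $T^*$, and we make no assertion about \eqref{lei} across that instant. The datum in Theorem \ref{T3} is unbounded. We do not know whether every bounded datum admits a dissipative solution satisfying \eqref{lei} on all of $(0,\infty)$.

\end{document}
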